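\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sign}{\mathrm{sign}}

\title[Grayson's theorem for the power curvature flow]{Grayson's theorem for the affine curvature flow and for all powers of the curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E10, 35K93, 35K65, 49Q20}
\keywords{Affine curvature flow, power curvature flow, embedded curves, convexity, minimizing movements}

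\begin{document}

\begin{abstract}
Motivated by a problem left open by Angenent, Sapiro and Tannenbaum, we study simple closed plane curves evolving by
$$
\sign(v)|v|^\alpha=-\kappa,\qquad \alpha>0,
$$
where $v$ is the normal velocity and $\kappa$ is the curvature. For $\alpha\ne1$ this equation is degenerate or singular at inflection points. We prove that, for every $\alpha>0$, every such curve of class $C^2$ stays embedded, becomes uniformly convex, and then shrinks to a point. In particular, under the affine curvature flow ($\alpha=3$) it is asymptotic to an ellipse, and for $\alpha<3$ it is asymptotic to a circle. We also show that the corresponding minimizing movement of De Giorgi is unique for all times.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma_0\subset\R^2$ be a simple closed curve, let $\alpha>0$, and set $f(r):=\sign(r)|r|^\alpha$. The \emph{power curvature flow} starting from $\Gamma_0$ is a family of curves $\Gamma_t$, enclosing bounded open sets $E_t$, whose outer normal velocity $v$ and curvature $\kappa$ satisfy
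\begin{equation}\label{flow}
f(v)=-\kappa\quad\text{on }\Gamma_t .
\end{equation}
For $\alpha=1$, Grayson \cite{Gr} proved that $\Gamma_t$ becomes convex, after which it shrinks to a round point by the theorem of Gage and Hamilton \cite{GH}. For $\alpha=3$, equation \eqref{flow} is the affine curvature flow, a basic model of image analysis \cite{AGLM,ST}. In this case Angenent, Sapiro and Tannenbaum \cite{AST} proved that $\Gamma_t$ shrinks to a point and that its total absolute curvature tends to $2\pi$. Their work leaves the following question, which makes sense for every exponent.

\begin{problem}\label{prob}
Does $\Gamma_t$ become convex before it disappears?
\end{problem}

We prove that the answer is positive for all $\alpha>0$ (Theorem \ref{teo:convex}). To our knowledge this was known only for $\alpha=1$.

For convex curves, \eqref{flow} has been studied in depth. A smooth uniformly convex curve shrinks to a point. After rescaling, it converges smoothly to a circle if $\alpha<3$ \cite{A98,A03} and to an ellipse if $\alpha=3$ \cite{A96,ST}. If $\alpha>3$, its isoperimetric ratio may blow up \cite{A02}. For nonconvex curves there is a general theory of uniformly parabolic flows, due to Angenent \cite{An90}, Oaks \cite{Oaks} and Chou and Zhu \cite{CZ}. It does not cover \eqref{flow}, whose diffusion coefficient at an inflection point is zero if $\alpha<1$ and infinite if $\alpha>1$. For the same reason we do not require solutions to be of class $C^\infty$.

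\begin{definition}[\textbf{Regular flow}]
A \emph{regular flow} is a family $\{\Gamma_t\}_{t\in[0,T)}$ of simple closed $C^2$-curves with the following properties. It is continuous in the $C^1$-topology, and its curvature is bounded on compact subintervals of $[0,T)$. For $t>0$ it satisfies \eqref{flow} and is locally the graph of a function $y(x,t)$ with $y_t,y_x,y_{xx}$ continuous.
\end{definition}

We first show that no singularity occurs while $E_t$ contains a disc of fixed size, and that the concave parts never become singular.

\begin{theorem}[\textbf{Existence, uniqueness and lower curvature bound}]\label{teo:exist}
Let $\alpha>0$ and let $\Gamma_0$ be a simple closed $C^2$-curve. There is a unique maximal regular flow $\{\Gamma_t\}_{t\in[0,T)}$ starting from $\Gamma_0$. Moreover:
\begin{itemize}
\item[\rm(i)] $T<+\infty$, and the inradius of $E_t$ tends to $0$ as $t\to T$;
\item[\rm(ii)] the flow is smooth where $t>0$ and $\kappa\ne0$;
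\item[\rm(iii)] $\kappa\ge -C_0$ on $[0,T)$, with $C_0$ depending only on $\alpha$ and $\Gamma_0$.
\end{itemize}
\end{theorem}

The main result is the solution of Problem \ref{prob}.

\begin{theorem}[\textbf{Eventual convexity}]\label{teo:convex}
In the setting of Theorem \ref{teo:exist} there is $t_c<T$ such that $\Gamma_t$ is smooth and has positive curvature for all $t\in(t_c,T)$. As $t\to T$, it shrinks to a point $x_*$.
\end{theorem}

Applying to $\Gamma_t$, $t>t_c$, the results on convex curves recalled above, we obtain:

\begin{corollary}[\textbf{Limit shapes}]
As $t\to T$, the curves $(T-t)^{-\frac{\alpha}{1+\alpha}}(\Gamma_t-x_*)$ converge smoothly to a circle if $\alpha<3$, and to an ellipse if $\alpha=3$.
\end{corollary}

Let us describe the difficulties and the methods.

\begin{itemize}
\item Theorem \ref{teo:exist} rests on the comparison of chords and arcs, introduced for $\alpha=1$ by Huisken \cite{Hu} and turned into a curvature estimate by Andrews and Bryan \cite{AB1}. We construct a stationary barrier for every $\alpha$. The idea of bounding $\kappa$ from below by working in the exterior of the curve appears, for isoperimetric profiles and $\alpha=1$, in \cite{AB2}.

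\item For $\alpha<1$ the chord-arc ratio stays controlled up to time $T$. An Aleksandrov reflection argument, as in \cite{CG}, then shows that $\Gamma_t$ becomes star-shaped about $x_*$. This forces convexity at later times.

\item For $\alpha>1$ the curve may become very thin. A flattened S-shaped curve has small negative curvature and total absolute curvature close to $2\pi$, and yet it is far from convex in the affine sense. So neither Theorem \ref{teo:exist}(iii) nor the result of \cite{AST} rules out such shapes.

\item The main new ingredient is Proposition \ref{prop:opposite}. Near time $T$, the curvature at a concave point is dominated, with a definite margin, by the curvature at all nearby points with almost opposite normal, \emph{even at different times}. We prove it by comparing one side of the curve with a slightly moved and rescaled copy of the other side. Motions which are small at a fixed time are arbitrarily large at the scale of the vanishing curve.
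\end{itemize}

Our last result concerns the variational scheme proposed for \eqref{flow} by De Giorgi \cite{DG}, following \cite{ATW}. Given $\tau>0$, let $E(\tau,0):=E_0$, and let $E(\tau,n+1)$ be any minimizer of
\begin{equation}\label{atw}
E\mapsto P(E)+\int_{E\Delta E(\tau,n)}f\Big(\frac{\dist(x,\p E(\tau,n))}{\tau}\Big)\,dx,
\end{equation}
where $P$ is the perimeter. Bellettini and Kholmatov \cite{BK} proved that $E(\tau,\lfloor t/\tau\rfloor)$ has subsequential limits as $\tau\to0^+$. They showed that the limit is unique for convex $E_0$, and that it agrees with a smooth stable solution whenever one exists. Level set solutions were obtained from the scheme in \cite{DeG}. In the plane we need neither convexity nor a smooth solution.

\begin{theorem}[\textbf{Uniqueness of the minimizing movement}]\label{teo:mm}
In the setting of Theorem \ref{teo:exist}, put $E_t:=\emptyset$ for $t\ge T$. Then, for any choice of minimizers,
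$$
\lim_{\tau\to0^+}|E(\tau,\lfloor t/\tau\rfloor)\Delta E_t|=0\quad\text{for all }t\ge0 .
$$
\end{theorem}

Section \ref{sec:notation} fixes the notation, and Section \ref{sec:exist} proves Theorem \ref{teo:exist}. In Section \ref{sec:angle} we study the tangent angle. Theorem \ref{teo:convex} is proved in Section \ref{sec:slow} for $\alpha<1$, and in Sections \ref{sec:opposite} and \ref{sec:fast} for $\alpha>1$; the case $\alpha=1$ is \cite{GH,Gr}. Section \ref{sec:mm} proves Theorem \ref{teo:mm}. The appendix contains two comparison principles.

\section{Notation and approximating flows}\label{sec:notation}

We set
$$
k:=1/\alpha,\qquad \phi(r):=f^{-1}(r)=\sign(r)|r|^k,\qquad F:=\phi(\kappa),
$$
so that $v=-F$. For a graph, with either orientation, the flow reads
\begin{equation}\label{graph}
y_t=G(y_x,y_{xx}),\qquad G(p,q):=(1+p^2)^{\frac{1-3k}{2}}\phi(q).
\end{equation}
Curves are oriented counterclockwise, with arclength $s$, length $L$ and outer unit normal $\nu$. The tangent angle $\theta$ is a real function on the universal cover, with $\theta(s+L)=\theta(s)+2\pi$ and $\theta_s=\kappa$. The letters $c,C$ denote positive constants, independent of time, which may change from line to line.

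Given an arc, we write $l$ for its length and $d$ for the distance between its endpoints. The chord-arc constant of $\Gamma=\p E$ is $\mu(\Gamma):=\inf\{d/l:\ 0<l\le L/2\}$. At each point $\Gamma$ has an inner and an outer tangent disc of radius $c\mu(\Gamma)/\max|\kappa|$. The inradius $r(E)$ satisfies
\begin{equation}\label{inradius}
r(E)\ge \mu(\Gamma)L/6 .
\end{equation}
To see this, cut $\Gamma$ into three closed arcs of equal length. By the Knaster--Kuratowski--Mazurkiewicz lemma, some point of $\overline E$ has a nearest boundary point on each of them. Two of these three points are at distance at least $L/3$ along $\Gamma$.

A circle of radius $\rho$ disappears in time $\rho^{k+1}/(k+1)$. By comparison with lines, the convex hull of $\Gamma_t$ is nonincreasing in $t$. We denote its support function by $h(e,t):=\max_{x\in\Gamma_t}x\cdot e$.

Fix a smooth odd function $\phi_1$ with $\phi_1'>0$ and $\phi_1(r)=\phi(r)$ for $|r|\ge1$, and let $\phi_j(r):=j^{-k}\phi_1(jr)$. Then $\phi_j\to\phi$ uniformly, $\phi_j(r)=\phi(r)$ for $|r|\ge1/j$, and $|r|\phi_j'(r)\le C(1+|r|^k)$. An \emph{approximating flow} is a smooth family of simple closed curves with $v=-\phi_j(\kappa)$; for it we write $F:=\phi_j(\kappa)$. This equation is strictly parabolic. Thus a solution exists for smooth data, and it can be continued while $|\kappa|$ and $1/\mu$ stay bounded \cite{An90}. Along normal trajectories,
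\begin{equation}\label{evol}
\p_t\,ds=-\kappa F\,ds,\qquad \theta_t=\phi_j'(\kappa)\theta_{ss},\qquad \kappa_t=F_{ss}+\kappa^2F .
\end{equation}

We shall use the Sturmian theorem \cite{An88}. Let $u\not\equiv0$ solve a linear strictly parabolic equation with smooth coefficients, either on a circle or on an interval at whose ends $u\ne0$. Then at positive times $u$ has finitely many zeros. Their number is nonincreasing, and it drops across any time at which there is a multiple zero. We apply this theorem only to approximating flows.

\section{Proof of Theorem \ref{teo:exist}}\label{sec:exist}

\subsection{Critical chords}
The computations in this and the next two subsections hold for regular flows and, with $\phi_j$ in place of $\phi$, for approximating flows. They use only the first variation of length. We let the endpoints of an arc move normally, since tangential motions do not contribute at a critical pair.

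\begin{lemma}\label{lem:chord}
Suppose that at some time $t>0$ the function $d-\psi(l)$ of the endpoints $x_1,x_2$ of an arc has a local minimum with $d>0$. Suppose that at this value of $l$
$$
\psi(l+\sigma)\ge\psi(l)+\sigma\cos\beta-\tfrac12\sigma^2B\sin\beta+o(\sigma^2)
$$
for some $\beta\in(0,\pi/2]$ and $B\ge0$. Then $\int|\kappa|\,ds\ge2\beta$ on the arc, and there are numbers $K_i=\pm\kappa(x_i)$ such that
\begin{equation}\label{chord}
\p_td=-\sin\beta\,\big(\phi(K_1)+\phi(K_2)\big),\qquad K_i\le\frac{\sin\beta}{d}+B,\qquad K_1+K_2\le4B .
\end{equation}
Moreover, either $K_1+K_2\le0$, or the two signs agree and $|\nu(x_1)+\nu(x_2)|=2\cos\beta$.
\end{lemma}

\begin{proof}
Let $w:=(x_2-x_1)/d$. By criticality, both unit tangents make the angle $\beta$ with $w$. By Rolle's theorem some tangent to the arc is parallel to $w$, whence $\int|\kappa|\ge2\beta$.

Define $K_i$ by $K_i\sin\beta=(-1)^i\kappa(x_i)\,w\cdot\nu(x_i)$. The formula for $\p_td$ follows because $\phi$ is odd. The second derivative of $d$ with respect to $x_i$ is $d^{-1}\sin^2\beta-K_i\sin\beta$, which gives the bound for $K_i$.

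If the two tangents are equal, move both endpoints forward at unit speed. Then $l$ is constant and $d''=-(K_1+K_2)\sin\beta$, so $K_1+K_2\le0$. Otherwise the tangents are symmetric about $w$. In this case the signs agree and the sum of the tangents is $2w\cos\beta$. Moving the endpoints apart at unit speed, we have $l'=2$ and again $d''=-(K_1+K_2)\sin\beta$. Hence $K_1+K_2\le4B$.
\end{proof}

In the situation of the lemma, Jensen's inequality gives
\begin{equation}\label{jensen}
-\p_tl=\int\kappa F\,ds\ge(2\beta)^{k+1}l^{-k}.
\end{equation}
For approximating flows this holds provided $2\beta/l\ge\frac{k+1}{kj}$. Indeed, the tangent line to $r^{k+1}$ at $r=2\beta/l$ is then nonpositive on $[0,1/j]$, so it lies below $r\phi_j(r)$ for all $r\ge0$.

\subsection{A stationary barrier}
Fix $\mu\in(0,1]$ and let $\beta_0:=\arccos(\mu/2)$. Given $N,\Lambda>0$, define $\bar\beta(l)$ by $\bar\beta e^{N\bar\beta^2/2}=\Lambda l$ until it reaches $\beta_0$, and by $\bar\beta:=\beta_0$ afterwards. For $0\le\eps<\beta_0$ let
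$$
\psi_\eps(l):=\int_0^l\cos\big(\max\{\bar\beta(\sigma),\eps\}\big)\,d\sigma .
$$
These functions are increasing and concave, and
\begin{equation}\label{psi}
\psi_0(l)\le\frac{\mu l}{2}+\frac{C(\mu,N)}{\Lambda},\qquad \psi_0(l)=l-\frac{\Lambda^2l^3}{6}+o(l^3)\quad\text{as }l\to0 .
\end{equation}

\begin{lemma}\label{lem:barrier}
There is $N=N(k,\mu)$ with the following property. If $\eps>0$ and $d-\psi_\eps(l)$ has a local minimum equal to zero, with $l>0$ and $t>0$, then $\p_t(d-\psi_\eps(l))>0$ there. For approximating flows this holds if $l\le L(0)$ and $j\ge j_0(k,\mu,\Lambda,L(0))$.
\end{lemma}

\begin{proof}
Put $\beta:=\max\{\bar\beta(l),\eps\}$, $b:=(1+N\beta^2)^{-1}$ and $A:=\beta^{-1}\tan\beta$. Lemma \ref{lem:chord} applies with $B=b\beta/l$, and $d=\psi_\eps(l)\ge l\cos\beta$. Hence the numbers $u_i:=K_il/(2\beta)$ satisfy
$$
u_i\le (A+b)/2,\qquad u_1+u_2\le2b .
$$
By \eqref{chord} and \eqref{jensen} it suffices to prove that $\phi(u_1)+\phi(u_2)<2/A$.

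On $(0,\beta_0]$ we have $1\le A\le A_0$ and $A\le1+C_1\beta^2$, with constants depending only on $\mu$. Choose $b_0>0$ such that $\phi(u)-\phi(u-2b_0)\le1/A_0$ for $0\le u\le A_0$.

Suppose $b\le b_0$ and $u_1\ge u_2$. We may assume $u_1\ge0$. Then $\phi(u_1)+\phi(u_2)\le\phi(u_1)-\phi(u_1-2b_0)\le1/A_0$.

Suppose $b>b_0$. Then $1-b\ge Nb_0\beta^2$, and therefore
$$
A\Big(\frac{A+b}{2}\Big)^k\le\exp\Big(C_1\beta^2-\frac k2(Nb_0-C_1)\beta^2\Big)<1
$$
if $N$ is large. This proves the required inequality.

For approximating flows, $\beta/l\ge\bar\beta(L(0))/L(0)>0$. So for large $j$ both \eqref{jensen} and the second case are unchanged. In the first case, the error caused by $\phi_j-\phi$ is smaller than the margin $1/A_0$.
\end{proof}

We fix this $N$. The initial inequality will come from the following observation: on a curve with $|\kappa|\le K$,
\begin{equation}\label{initial}
d\ge\mu l\ \text{ and }\ \Lambda\ge\Lambda_0(k,\mu,K)\quad\Longrightarrow\quad d\ge\psi_0(l).
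\end{equation}
For $l\le2\beta_0/K$ this holds because $d\ge\int_0^l\cos(K\sigma/2)\,d\sigma$ and $K\sigma/2\le\bar\beta(\sigma)$ when $\Lambda$ is large. For longer arcs it follows from \eqref{psi}.

\subsection{Curvature bounds}

\begin{lemma}\label{lem:bounds}
{\rm(i)} If $B_\rho(q)\subset E_t$ for $t\in[t_1,t_2]$, then $\mu(\Gamma_t)\ge2\rho\,\mu(\Gamma_{t_1})/L(0)$ for these $t$.

{\rm(ii)} If $\mu(\Gamma_t)\ge\mu$ on $[0,t_1]$, then $|\kappa|\le C/L(t_1)$ on $[0,t_1]$. Here $C$ depends only on $k$, $\mu$, and bounds for the initial length and curvature. For approximating flows, $j$ must be large in terms of these data and of a lower bound for $L(t_1)$.
\end{lemma}

\begin{proof}
(i) Let $\omega$ be the signed angle swept around $q$ by a positively oriented arc. Complementary arcs have angles adding up to $2\pi$. So it suffices to fix $0<m<2\rho\mu(\Gamma_{t_1})/L(0)$ and show that $d>ml$ for all arcs with $\omega\le\pi$.

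At time $t_1$ this is clear if $l\le L/2$. If $l>L/2$, the complementary arc has length at least $\pi\rho$, so $d\ge\pi\rho\mu(\Gamma_{t_1})>ml$. At all times the inequality holds for very short arcs. It also holds when $\omega=\pi$, because then $d\ge2\rho$. Hence, at a first time of equality, Lemma \ref{lem:chord} applies with $B=0$. It gives $\p_td\ge0>\p_tl$, a contradiction.

(ii) Let $\Lambda=C/L(t_1)$ with $C$ large, and let $\eps>0$. Consider arcs with $0<l\le L/2$. The inequality $d>\psi_\eps(l)$ holds at $t=0$ by \eqref{initial}, and for $l=L/2$ by \eqref{psi}. It holds for very short arcs because $\psi_\eps'(0)<1$. By Lemma \ref{lem:barrier} it holds on $[0,t_1]$. Let $\eps\to0$. Since $d=l-\kappa^2l^3/24+o(l^3)$, \eqref{psi} yields $|\kappa|\le2\Lambda$.
\end{proof}

\subsection{Existence and uniqueness}
Let $\Gamma^j_t$ be the approximating flows starting from smooth curves which converge to $\Gamma_0$ in $C^2$. Let $T$ be the supremum of the times $t_1$ such that, for some $\rho>0$ and all large $j$, the flow $\Gamma^j$ exists on $[0,t_1]$ with inradius at least $2\rho$.

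A disc of radius $2\rho$ keeps radius at least $\rho$ for a time $c\rho^{k+1}$. So, while the inradius is at least $2\rho$, finitely many applications of Lemma \ref{lem:bounds}(i) bound $\mu(\Gamma^j_t)$ from below. Lemma \ref{lem:bounds}(ii) then bounds the curvature uniformly in $j$, and the flow can be continued. Comparison with circles now gives $0<T<+\infty$. By Lemma \ref{lem:stability}, $\Gamma_t^j$ converges, locally uniformly on $[0,T)$ and in $C^1$, to an embedded curve $\Gamma_t=\p E_t$. Comparison with an inscribed circle gives
\begin{equation}\label{life}
r(E_t)^{k+1}\le(k+1)(T-t).
\end{equation}

We now improve the convergence. Let $\Phi_j(r):=\int_0^r\phi_j$. On $[0,t_1]$, with $t_1<T$, \eqref{evol} gives
\begin{align*}
\frac d{dt}\int\Phi_j(\kappa)\,ds&\le-\int F_s^2\,ds+C,\\
\frac d{dt}\int F_s^2\,ds&=\int\big[-2\phi_j'(\kappa)F_{ss}(F_{ss}+\kappa^2F)+\kappa FF_s^2\big]ds\le C+C\int F_s^2\,ds .
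\end{align*}
In the last step we used that $\kappa^4\phi_j'(\kappa)$ is bounded. It follows that $\int F_s^2\,ds\le C/t$. Thus the curvatures $\phi_j^{-1}(F)$ are equicontinuous in $s$, and
\begin{equation}\label{C2}
\Gamma^j_t\to\Gamma_t\quad\text{in $C^2$, locally uniformly for }t\in(0,T).
\end{equation}
Therefore $\Gamma_t$ is a regular flow. It is maximal by \eqref{life} and unique by Lemma \ref{lem:stability}. Where $\kappa\ne0$ the equations are locally uniformly parabolic, so interior estimates give smoothness. This proves (i) and (ii).

From now on $\Gamma_t$ denotes this flow.

\subsection{The lower bound for the curvature}
Call two points of the universal cover of $\Gamma_t$ an \emph{exterior pair} if the segment between them avoids $E_t$ and, together with the arc between them, has winding number zero around $E_t$. Modulo periods, exterior pairs form a compact set over compact time intervals. On this set $d=0$ only if $l=0$. Hence $d\ge\mu l$ for all exterior pairs of $\Gamma_0$ and some $\mu>0$.

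Choose $\Lambda$ by \eqref{initial} and let $\eps>0$. Let $m(t)$ be the infimum of $d/\psi_\eps(l)$ over exterior pairs with $l>0$. Then $m(0)>1$, and the ratio exceeds $1$ for very short arcs. If $m>1$ fails at some time, there is a first time at which $m\le1$. At that time choose a minimizing pair $x_1,x_2$ with least $d$.

The open segment $(x_1,x_2)$ does not meet $\Gamma_t$. Otherwise, lifting a point of contact suitably, we could split the pair into two exterior pairs with $d=d_1+d_2$ and $l\le l_1+l_2$. Since $\psi_\eps$ is increasing and subadditive, both would be minimizing.

The segment is also transversal to $\Gamma_t$ at its ends. If it were tangent at $x_1$, slide $x_1$ slightly along $\Gamma_t$ towards $x_2$. Then shorten the new segment at both ends until its interior is disjoint from $\Gamma_t$. We obtain an exterior pair whose endpoints have moved by a small total arclength $\sigma>0$, each in a direction almost parallel to the segment. So $d$ has decreased by $\sigma+o(\sigma)$, while $\psi_\eps(l)$ has decreased by at most $\sigma\cos\eps$. This contradicts minimality.

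Thus all nearby pairs, at nearby times, are exterior. In particular $m=1$ at the time considered, and Lemma \ref{lem:barrier} gives a contradiction. Letting $\eps\to0$, we get $d\ge\psi_0(l)$ for all exterior pairs and all $t<T$. Near a point with $\kappa<0$ all short chords are exterior. Hence $\kappa\ge-2\Lambda$, which is (iii). \qed

\section{The tangent angle and the total curvature}\label{sec:angle}

Let $N(a,t)\ge1$ be the number of sign changes of $\theta(\cdot,t)-a$ on the universal cover. Since $\theta(\cdot,t)$ is $C^1$, its regular values form an open set of full measure, and
\begin{equation}\label{area}
\int_{\Gamma_t}|\kappa|\,ds=\int_0^{2\pi}N(a,t)\,da .
\end{equation}
If $a$ is a regular value at a time $t_0>0$, then $N(a,t)\le N(a,t_0)$ for $t\ge t_0$. This follows from \eqref{C2} and the Sturmian theorem.

\begin{lemma}[\textbf{Persistence of arcs}]\label{lem:persist}
Let $[a_1,a_2]$ consist of regular values at time $t_0>0$, and let $n:=N(a_1,t_0)$. Suppose that $N(a_1,t),N(a_2,t)\ge n$ along a sequence $t\to T$. Then for $t\in[t_0,T)$ the set $\{a_1<\theta<a_2\}$ consists of $n$ continuously moving arcs, each mapped bijectively onto $(a_1,a_2)$ by $\theta$. Moreover, $|\kappa|\ge c>0$ where $\theta$ lies in a given compact subset of $(a_1,a_2)$.
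\end{lemma}

\begin{proof}
Let $t_1$ belong to the sequence, and consider the approximating flow for large $j$. The function $\theta-a_i$ has $n$ zeros at time $t_0$ and at least $n$ at time $t_1$. So its zeros are simple for $t\in[t_0,t_1)$. The zero curves bound $n$ strips, whose union is $\{a_1\le\theta\le a_2\}$. On the parabolic boundary of each strip $F$ has a strict sign. By the maximum principle it has the same sign inside.

In a strip we can therefore use $\theta$ as a parameter, and \eqref{evol} becomes
$$
F_t=\kappa^2\phi_j'(\kappa)(F_{\theta\theta}+F).
$$
The coefficient is bounded where $|F|\le1$. Comparison gives
$$
|F|\ge c\,e^{-C(t-t_0)}\sin\frac{\pi(\theta-a_1)}{a_2-a_1},
$$
with constants independent of $j$ and $t_1$. Let $j\to\infty$ and then $t_1\to T$.
\end{proof}

Call a value $a$ \emph{good} at time $t_0>0$ if $\theta(\cdot,t_0)$ takes it at exactly one point, and $\kappa>0$ there. For $n=1$ the hypothesis of Lemma \ref{lem:persist} on later times is automatic. Hence:
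\begin{equation}\label{good}
\begin{gathered}
\text{if $a$ is good at time $t_0$, then all values near $a$ are good for all $t\in[t_0,T)$,}\\
\text{with $\kappa\ge c>0$ at the corresponding points.}
\end{gathered}
\end{equation}
For $\alpha=3$, the second assertion of the next proposition is due to \cite{AST}.

\begin{proposition}\label{prop:total}
Almost every value is good at some time, and $\int_{\Gamma_t}|\kappa|\,ds\to2\pi$ as $t\to T$.
\end{proposition}

\begin{proof}
Almost every $a$ is regular at all rational times. For such $a$, the number $N(a,t)$ is nonincreasing along rational times, so it is eventually equal to some $N_\infty(a)$. By \eqref{area} the total curvature is nonincreasing, and it suffices to show that $N_\infty=1$ almost everywhere.

Suppose not. Then for some rational $t_0$ a set of values of positive measure satisfies $N(a,t_0)=N_\infty(a)\ge3$. Two of these values lie in one interval of regular values at time $t_0$. Lemma \ref{lem:persist} provides an arc, with a fixed range of $\theta$, on which $-C_0\le\kappa\le-c$ for all $t\in[t_0,T)$.

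The support function of this arc is Lipschitz in $t$ and bounded in $C^2$. So the arc converges as $t\to T$. In suitable coordinates and for $t$ near $T$, it therefore contains a graph $y(x,t)$, $|x|\le\rho$, with
$$
|y_x|\le1,\qquad c\le y_{xx}\le C,
$$
and with $E_t$ locally below it. Let
$$
z(x,t):=y(x,t)-\delta\big(\rho^2-x^2-\Lambda(t-t_1)\big).
$$
The function $G$ in \eqref{graph} is smooth for $q>0$. So we can fix $\Lambda$ such that $z_t>G(z_x,z_{xx})$ for all small $\delta>0$. Choose $t_1$ with $\Lambda(T-t_1)<\rho^2/2$. Then choose $\delta$ so small that at time $t_1$ the closed lens $\{(x,\xi):z\le\xi\le y\}$ meets $\Gamma_{t_1}$ only along its upper side.

Since $\Gamma_t$ is embedded, another part of it could first touch the lens only at an interior point of the lower side. This is excluded by $z_t>G(z_x,z_{xx})$. Hence the open lens stays in $E_t$ up to time $T$, which contradicts \eqref{life}.
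\end{proof}

We can now simplify the goal.

\begin{lemma}\label{lem:reduction}
If $\Gamma_t$ shrinks to a point and is convex for $t$ near $T$, then the conclusion of Theorem \ref{teo:convex} holds.
\end{lemma}

\begin{proof}
Let the point be the origin, and let $e$ be a unit vector. By Lemma \ref{lem:reflection}, $h(e,t)>0$ for all $t<T$, while $h(e,t)\to0$. So at some time arbitrarily close to $T$ the curvature is positive at a point with normal $e$. By convexity the corresponding value of $\theta$ is good. By \eqref{good} and compactness of the unit circle, $\kappa>0$ everywhere for $t$ near $T$. Smoothness follows from Theorem \ref{teo:exist}(ii).
\end{proof}

\section{The degenerate case: proof of Theorem \ref{teo:convex} for $\alpha<1$}\label{sec:slow}

We use Huisken's ratio \cite{Hu}
$$
m(t):=\inf\frac{d}{\Psi},\qquad \Psi:=\frac L\pi\sin\frac{\pi l}{L}.
$$
It satisfies $\mu(\Gamma_t)\le m(t)\le\frac\pi2\mu(\Gamma_t)$, and it is locally Lipschitz where $t>0$ and $m<1$. The next lemma holds for all $k>0$.

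\begin{lemma}\label{lem:huisken}
For almost every $t$ with $m(t)<1/2$, a minimizing pair $x_1,x_2$ satisfies $d\le mL$ and
\begin{equation}\label{ratio}
\frac{m'}{m}\ge-\frac{\big(\phi(K_1)+\phi(K_2)\big)^+}{d}+\frac{c}{L^{k+1}},\qquad K_1+K_2\le\frac{Cd}{L^2}.
\end{equation}
Here either $K_1+K_2\le0$, or $(K_1,K_2)=\pm(\kappa(x_1),\kappa(x_2))$ and $|\nu(x_1)+\nu(x_2)|\le2m$.
\end{lemma}

\begin{proof}
Take $l\le L/2$ and put $\vartheta:=\pi l/L$. Apply Lemma \ref{lem:chord} with $\psi=m\Psi$. Then $\cos\beta=m\cos\vartheta$, so $\beta\ge\pi/3$, and $B\sin\beta=\pi^2d/L^2$. By \eqref{jensen}, $-\p_tL\ge-\p_tl\ge cL^{-k}$. Therefore
$$
-\p_t\Psi=-\cos\vartheta\,\p_tl-\tfrac1\pi(\sin\vartheta-\vartheta\cos\vartheta)\,\p_tL\ge cL^{-k}.
$$
It remains to use $m'/m=\p_td/d-\p_t\Psi/\Psi$.
\end{proof}

Assume now that $k>1$.

\smallskip
{\it Step 1: the curve does not become thin.} Suppose that $S:=K_1+K_2>0$ in Lemma \ref{lem:huisken}. By Theorem \ref{teo:exist}(iii), either both $K_i\ge-C_0$ or both $K_i\le C_0$. In each case $|K_i|\le C_0+S$, so $\phi(K_1)+\phi(K_2)\le CS(1+S^{k-1})$. Thus, whatever the sign of $S$,
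$$
\frac{m'}m\ge-\frac{C}{L^2}+\frac{c-Cm^{k-1}}{L^{k+1}} .
$$
When $m$ is small the right-hand side is bounded from below, because $k+1>2$. Hence $\mu(\Gamma_t)\ge c$ on $[0,T)$. By \eqref{inradius} and \eqref{life}, $L\to0$. So $\Gamma_t$ shrinks to a point, which we take as the origin.

\smallskip
{\it Step 2: the curve becomes star-shaped.} By Lemma \ref{lem:bounds}(ii), $|\kappa|\le C/L$. So $E_t$ is a union of discs of radius $cL$, and Lemma \ref{lem:reflection} gives $h(\cdot,t)\ge cL$.

Fix $x\in\Gamma_t$ and normalize $\theta(x)=0$. Along any arc of length at most $L$, the angle $\theta$ decreases by at most $C_0L$. Go around $\Gamma_t$ starting from $x$. Up to a point with $\theta=\pi$ we have $\sin\theta\ge-C_0L$, and from there on $\sin\theta\le C_0L$. Integrating, we find $(x'-x)\cdot\nu(x)\le C_0L^2$ for all $x'\in\Gamma_t$. Hence
$$
x\cdot\nu(x)\ge h(\nu(x),t)-C_0L^2\ge cL-C_0L^2 .
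$$
Consequently there are $t_0\in(0,T)$ and a disc $D$ around the origin such that $(x-q)\cdot\nu(x)>0$ for all $x\in\Gamma_{t_0}$ and $q\in D$.

\smallskip
{\it Step 3: convexity.} Let $u$ be a nonconstant affine function vanishing somewhere in $D$. By Step 2 it has exactly two zeros on $\Gamma_{t_0}$, both simple. Along an approximating flow, $u_t=(\phi_j(\kappa)/\kappa)u_{ss}$. By the Sturmian theorem and \eqref{C2}, $u$ changes sign at most twice on $\Gamma_t$ for every $t\ge t_0$.

For $t$ near $T$ we have $\Gamma_t\subset D$. If $\kappa<0$ at some point, a line parallel and close to the tangent there would be crossed at least four times. So $\Gamma_t$ is convex, and Lemma \ref{lem:reduction} applies. \qed

\section{Curvature at opposite points}\label{sec:opposite}

In this section $k>0$ is arbitrary.

\begin{proposition}[\textbf{Opposite points}]\label{prop:opposite}
There is $\eps>0$ with the following property. Let $t,t'\in(T-\eps,T)$, and let $z\in\Gamma_t$ and $z'\in\Gamma_{t'}$ satisfy
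$$
|z-z'|<\eps,\qquad |\nu(z,t)+\nu(z',t')|<\eps,\qquad \kappa(z,t)<0 .
$$
Then
\begin{equation}\label{gap}
\kappa(z',t')\ge(1+\eps)\,|\kappa(z,t)| .
\end{equation}
\end{proposition}

\begin{proof}
{\it Step 1: two graphs.} By Proposition \ref{prop:total} and \eqref{good}, we can choose coordinates, $t_0<T$ and $\eta>0$ such that all values within $\eta$ of $\pm\pi/2$ are good for $t\ge t_0$. Then $\Gamma_t$ has exactly two vertical tangents. It consists of two graphs $y^-<y^+$ over a shrinking interval, which meet at two tips.

Fix $t_1\in(t_0,T)$. Given $\sigma\in\R$ and a similarity $g(\zeta)=\lambda R\zeta+\zeta_0$, with $R$ a rotation, the curves
$$
\widetilde\Gamma_t:=g\big(\Gamma_{t_1+\sigma+\lambda^{-k-1}(t-t_1)}\big),\qquad t\ge t_1,
$$
also solve \eqref{flow}. If $(g,\sigma)$ is close to $(\mathrm{id},0)$, they too consist of two graphs $\tilde y^\pm$. Let
$$
u:=\tilde y^+-y^-
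$$
on the common interval of definition $I(t)$. This interval is nonincreasing in $t$. As long as it has interior points, $u_x\to+\infty$ at its left end and $u_x\to-\infty$ at its right end.

\smallskip
{\it Step 2: the time $t_1$.} We claim that there is $c_1>0$ such that, for all $(g,\sigma)$ close to $(\mathrm{id},0)$, every critical value of $u(\cdot,t_1)$ exceeds $c_1$.

At a critical point the two curves have opposite outer normals. So, if the claim failed, we would find in the limit a point of the closed upper graph of $\Gamma_{t_1}$ and a point of the closed lower graph with opposite normals. They would have the same abscissa, and the first would not lie above the second. Then both would be the same tip, which is absurd.

\smallskip
{\it Step 3: later times.} We claim that, for such $(g,\sigma)$ and any $t'>t_1$, the function $u(\cdot,t')$ has no strict interior local minimum with value $0$.

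Otherwise there are $b\in(0,c_1)$ and $x_1<x_2<x_3$ with $u(x_2,t')<b<u(x_i,t')$ for $i=1,3$. Consider the topological rectangle
$$
Q:=\{(x,t):\ t_1\le t\le t',\ x\in\overline{I(t)}\}.
$$
By \eqref{graph}, $u_t\le0$ at interior spatial maxima of $u$, and $u_t\ge0$ at interior spatial minima. By Step 1, no spatial maximum lies on the lateral boundary.

It follows that every component of $\{u>b\}$ in $Q$ meets $\{t=t_1\}$. Indeed, otherwise for small $\delta>0$ the maximum of $u-\delta t$ over its closure would be attained at an interior spatial maximum with $u_t\ge\delta$.

By Step 2 the set $\{u(\cdot,t_1)>b\}$ is an interval. Hence $(x_1,t')$ and $(x_3,t')$ are joined by a path in $\{u>b\}$. This path prevents the component of $\{u<b\}$ containing $(x_2,t')$ from reaching the bottom or the lateral sides of $Q$. Minimizing $u+\delta t$ over the closure of that component, we get a contradiction.

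\smallskip
{\it Step 4: conclusion.} Let $z,z',t,t'$ be as in the statement. Take $\lambda=(1+\eps)^{-1}$, and choose $R,\zeta_0,\sigma$ so that
$$
R\nu(z,t)=-\nu(z',t'),\qquad g(z)=z',\qquad \widetilde\Gamma_{t'}=g(\Gamma_t).
$$
Then $(g,\sigma)$ is within $C\eps$ of $(\mathrm{id},0)$, so Step 3 applies if $\eps$ is small. Since $\kappa(z,t)<0$, the tangent at $z$ makes an angle at least $\eta$ with the vertical. So the common tangent of $\widetilde\Gamma_{t'}$ and $\Gamma_{t'}$ at $z'$ has a finite slope $p$.

Steps 2 and 3 also hold with the upper and lower graphs interchanged. We may thus assume that $z'$ lies on the graphs of $\tilde y^+$ and $y^-$. At this point
$$
u=u_x=0,\qquad u_{xx}=-(1+p^2)^{3/2}\big((1+\eps)\kappa(z,t)+\kappa(z',t')\big).
$$
By Step 3, $u_{xx}\le0$. This is \eqref{gap}.
\end{proof}

Let $\mathcal K$ be the intersection of the convex hulls of the curves $\Gamma_t$, $t<T$. Call a unit vector $e$ \emph{flat at} $z\in\mathcal K$ if there are $t_i\to T$ and $z_i\in\Gamma_{t_i}$ with
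$$
z_i\to z,\qquad \nu(z_i,t_i)\to e,\qquad \limsup_{i\to\infty}\kappa(z_i,t_i)\le0 .
$$

\begin{lemma}\label{lem:flat}
If $\mathcal K$ lies on a line orthogonal to $e$, then $e$ and $-e$ cannot both be flat at every point of $\mathcal K$.
\end{lemma}

\begin{proof}
Suppose that they are. By Proposition \ref{prop:opposite}, for $t$ near $T$ we have $\kappa\ge0$ at all points whose normal is close to $\pm e$. So each of the two corresponding values of $\theta$ is taken on a connected set.

The width $h(e,t)+h(-e,t)$ is positive and tends to zero. Hence at some such time $\kappa>0$ at a point with normal $e$ or $-e$, and the value of $\theta$ there is good. By \eqref{good}, that normal is flat at no point.
\end{proof}

\begin{corollary}\label{cor:opposite}
The set $\mathcal K$ is a point. Moreover there is $c_2>0$ such that, for $t>T-c_2$ and $z,z'\in\Gamma_t$,
\begin{equation}\label{sum}
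|\nu(z)+\nu(z')|<c_2\quad\Longrightarrow\quad\kappa(z)+\kappa(z')\ge c_2 .
\end{equation}
\end{corollary}

\begin{proof}
By Proposition \ref{prop:total}, the negative variation of $\theta$ tends to zero. So along a sequence $t\to T$ the curves converge to a closed convex curve, and by \eqref{life} it encloses no disc. If $\mathcal K$ is not a point, it is therefore a segment, traversed twice.

On compact subarcs of each traversal, away from the endpoints, $\theta$ converges uniformly to a constant. By the mean value theorem, both normals to $\mathcal K$ are flat at every point of $\mathcal K$. This contradicts Lemma \ref{lem:flat}.

Suppose now that \eqref{sum} fails for every $c_2$. Then there are $t_i\to T$ and $z_i,z_i'\in\Gamma_{t_i}$, with normals converging to some $e$ and $-e$, such that $\limsup(\kappa(z_i)+\kappa(z_i'))\le0$. For large $i$, \eqref{gap} gives
$$
\max\{\kappa(z_i),\kappa(z_i')\}\le(1+\eps^{-1})\big(\kappa(z_i)+\kappa(z_i')\big).
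$$
Thus $\pm e$ are flat at the point $\mathcal K$, again contradicting Lemma \ref{lem:flat}.
\end{proof}

\section{The singular case: proof of Theorem \ref{teo:convex} for $\alpha>1$}\label{sec:fast}

Let $k<1$. By Corollary \ref{cor:opposite} we may assume that $\Gamma_t$ shrinks to the origin. We first show that the curve is short at suitable times. We then show that this leaves enough time for the concave arcs to disappear.

\begin{lemma}\label{lem:short}
There are $C_2>0$ and $t_i\to T$ such that $L(t_i)^2\le C_2(T-t_i)$.
\end{lemma}

\begin{proof}
Consider the pair in Lemma \ref{lem:huisken} when $t$ is near $T$ and $m<\min\{c_2,1\}/2$. If $S:=K_1+K_2>0$, then \eqref{sum} shows that $K_i=\kappa(x_i)$ and $S\ge c_2$. Since $k<1$,
$$
\phi(K_1)+\phi(K_2)\le2S^k\le CS\le Cd/L^2 .
$$
Hence $m'/m\ge-C/L^2$ almost everywhere on this set of times.

Suppose that $L^2/(T-t)\to+\infty$. Then for each $\delta>0$ we get $m(t)\ge c_\delta(T-t)^\delta$. By \eqref{inradius} and \eqref{life},
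$$
T-t\ge c\,(mL)^{k+1}\ge c_\delta'\,(T-t)^{(k+1)(\delta+1/2)} .
$$
For small $\delta$ the last exponent is less than $1$, a contradiction.
\end{proof}

By Proposition \ref{prop:total} and \eqref{good}, there are finitely many values which are good for all $t$ near $T$ and which divide the circle of directions into intervals shorter than $\pi/2$. They cut $\Gamma_t$ into finitely many arcs. In suitable fixed coordinates each arc is a graph $y(x,t)$, with $|y_x|\le1$ and with $E_t$ locally below it.

Fix one such arc. Let $V:=y_t$, and let $M(t)$ be the maximum of its positive part. The function $V$ is positive exactly where $\kappa<0$, and it is negative at the ends of the arc. By Theorem \ref{teo:exist}(iii), $M\le C$. Where $V>0$ the flow is smooth, and differentiating \eqref{graph} gives
\begin{equation}\label{V}
V_t=aV_{xx}+bV_x,\qquad a\ge cV^{1-1/k},\qquad |b|\le CV .
\end{equation}
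In particular $M$ is nonincreasing. By Lemma \ref{lem:reduction} it suffices to prove that $M$ vanishes before time $T$.

\begin{lemma}\label{lem:decay}
There is $C_3>0$ with the following property. Let $\sigma\in(0,1]$ and $M(t_1)>0$, and suppose that
$$
t_2:=t_1+\sigma L(t_1)^2M(t_1)^{1/k-1}<T .
$$
Then $M(t_2)\le(1-e^{-C_3/\sigma})M(t_1)$.
\end{lemma}

\begin{proof}
The origin lies in the convex hull of $\Gamma_t$, so $|x|\le L(t_1)$ for $t\ge t_1$. Set
$$
X:=\frac{x}{L(t_1)},\qquad \varsigma:=\frac{t-t_1}{L(t_1)^2M(t_1)^{1/k-1}},\qquad W:=\frac V{M(t_1)}\le1 .
$$
Where $W>0$, \eqref{V} becomes $W_\varsigma=\tilde aW_{XX}+\tilde bW_X$, with $\tilde a\ge c$ and $|\tilde b|\le C$. Let
$$
\chi:=e^{-3\Lambda}\big(e^{\Lambda(3\varsigma/\sigma-1-X)}-1\big),\qquad |X|\le1,\quad 0\le\varsigma\le\sigma .
$$
Then $\chi<1$, and $\chi\le0$ at $\varsigma=0$. If $\Lambda=C'/\sigma$ with $C'\ge1$ large, then $\chi_\varsigma<\tilde a\chi_{XX}+\tilde b\chi_X$.

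At a positive maximum of $W+\chi-1$ we would have $\varsigma>0$ and $W>0$. So the point would be interior to the arc, contradicting the maximum principle. Hence $W\le1-\chi$. At $\varsigma=\sigma$ we have $\chi\ge e^{-3\Lambda}(e^\Lambda-1)\ge e^{-3\Lambda}$, which proves the lemma.
\end{proof}

\begin{proof}[Conclusion of the proof]
Suppose that $M>0$ up to time $T$. Since $M$ is bounded, Lemma \ref{lem:decay} applies, with one fixed small $\sigma$, at each time $t_i$ of Lemma \ref{lem:short}. As $M$ is nonincreasing, it follows that $M(t)\to0$.

Now start at $t_i$ and apply Lemma \ref{lem:decay} repeatedly with $\sigma=1$. With $\gamma:=1-e^{-C_3}$, the total time required is at most
$$
L(t_i)^2M(t_i)^{1/k-1}\sum_{n\ge0}\gamma^{n(1/k-1)}\le C\,M(t_i)^{1/k-1}(T-t_i).
$$
For large $i$ this is less than $T-t_i$. So all the steps are admissible, and $M$ vanishes before $T$, a contradiction. This completes the proof of Theorem \ref{teo:convex}.
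\end{proof}

\section{Minimizing movements: proof of Theorem \ref{teo:mm}}\label{sec:mm}

We use one estimate from \cite[Section 3.1]{BK}: the set $E(\tau,n+1)\Delta E(\tau,n)$ lies within distance $C\tau^{\alpha/(1+\alpha)}$ of $\p E(\tau,n)$. We denote by $\sd_A$ the signed distance from $\p A$, negative in $A$.

Let $A_t$, $t\in[0,t_1]$, be a smooth family of smooth bounded sets with $f(v)+\kappa>0$ on $\p A_t$. We claim that, for small $\tau$ and $t+\tau\le t_1$,
$$
E(\tau,n)\subset A_t\quad\Longrightarrow\quad E(\tau,n+1)\subset A_{t+\tau}.
$$
Write $E:=E(\tau,n+1)$, $A:=A_{t+\tau}$ and $u:=\sd_A$. The set $E\setminus A$ lies in a thin tubular neighbourhood of $\p A$, in which $u$ is smooth. The divergence theorem gives $P(E)-P(E\cap A)\ge\int_{E\setminus A}\Delta u\,dx$. Comparing $E$ with $E\cap A$ in \eqref{atw}, we obtain
$$
\int_{E\setminus A}\Big[\Delta u+f\Big(\frac{\sd_{E(\tau,n)}}\tau\Big)\Big]dx\le0 .
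$$
On $E\setminus A$ we have $\Delta u=\kappa+o(1)$ and $\sd_{E(\tau,n)}\ge\sd_{A_t}\ge\tau(v+o(1))$, where $\kappa$ and $v$ are evaluated at the nearest point of $\p A$. So the integrand is positive, and $|E\setminus A|=0$. The same argument with $E\cup A$ shows that families with $f(v)+\kappa<0$ are inner barriers.

Fix $t_1<T$, and let $E^j_t$ be the set enclosed by $\Gamma_t^j$. Define
$$
A_t^\pm:=\{\sd_{E_t^j}<\pm\delta e^{\Lambda t}\}.
$$
By \eqref{parallel}, these are outer and inner barriers on $[0,t_1]$ if we choose first $\Lambda$ large, then $\delta$ small, and then $j$ large. For such $j$ we also have $A_0^-\subset E_0\subset A_0^+$. Letting $\tau\to0$, then $j\to\infty$ and then $\delta\to0$, we get the assertion for $t\le t_1$.

Finally, a fixed disc is an outer barrier, and $\Gamma_t$ shrinks to a point. This gives the assertion for $t\ge T$. \qed

\appendix
\section{Comparison principles}

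Both lemmas below rest on the following estimate for parallel curves, which holds for every $k>0$:
\begin{equation}\label{parallel}
\Big|\phi(\kappa)-\phi\Big(\frac{\kappa}{1+\delta\kappa}\Big)\Big|\le C|\delta|\,|\kappa|^{k+1}\qquad\text{if }|\delta\kappa|\le\tfrac12 .
\end{equation}

\begin{lemma}[\textbf{Stability}]\label{lem:stability}
Let $\Gamma^{(1)}_t,\Gamma^{(2)}_t$, $t\in[0,t_1]$, be regular or approximating flows, with speed functions $\phi^{(1)},\phi^{(2)}$. Suppose that they have inner and outer tangent discs of radius $\rho$. Let $\delta_0$ be their initial Hausdorff distance plus $\sum_i\sup|\phi^{(i)}-\phi|$. If $\delta_0$ is small, their Hausdorff distance stays below $C(k,\rho,t_1)\delta_0$.
\end{lemma}

\begin{proof}
Let $\delta(t):=\max_{x\in\Gamma^{(1)}_t}\dist(x,\Gamma^{(2)}_t)$, and suppose $0<\delta<\rho/2$. Let $x_1$ realize the maximum and let $x_2\in\Gamma^{(2)}_t$ be its nearest point. Compute both curvatures $\kappa_1,\kappa_2$ with respect to the normal $(x_1-x_2)/\delta$; the equations do not depend on this choice.

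The first curve touches a parallel curve of the second, so $\kappa_1\ge\kappa_2/(1+\delta\kappa_2)$. By \eqref{parallel}, almost everywhere
$$
\delta'=\phi^{(2)}(\kappa_2)-\phi^{(1)}(\kappa_1)\le C\delta+\delta_0 .
$$
Apply Gronwall's lemma, and then exchange the two flows.
\end{proof}

\begin{lemma}[\textbf{Reflection}]\label{lem:reflection}
Let a regular flow shrink to the origin, and let $E_{t_0}$ be a union of open discs of radius $\rho$. Then $h(e,t_0)\ge\rho$ for every unit vector $e$.
\end{lemma}

\begin{proof}
Let $b:=h(e,t_0)-\rho$ and $H:=\{x:\ x\cdot e\ge b\}$, and let $x\mapsto x^*$ be the reflection across $\p H$. Set
$$
\delta(t):=\max\{\dist(x^*,\overline{E_t}):\ x\in\overline{E_t}\cap H\},
$$
with $\delta(t):=0$ if $\overline{E_t}\cap H$ is empty. This function is continuous. The centres of the discs satisfy $x\cdot e\le b$, so $\delta(t_0)=0$.

When $\delta$ is small and positive, the maximum is attained at a point of $\Gamma_t\setminus\p H$. There the reflected curve touches the outer parallel curve of $\Gamma_t$ from the inside. As in Lemma \ref{lem:stability}, $\delta'\le C\delta$ locally in time. Hence $\delta\equiv0$.

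If $b<0$, then for $t$ near $T$ the set $\overline{E_t}$ lies in the interior of $H$. It then cannot contain its mirror image, a contradiction. Therefore $b\ge0$.
\end{proof}

\end{document}
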